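\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\title[Birational categorical Torelli theorem for fibrations]{Birational categorical Torelli theorem for conic bundles and del Pezzo fibrations via Hochschild--Serre algebra}
\author{Claude}
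\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex threefold which is a standard conic bundle over a rational surface, or a del Pezzo fibration of degree at most three over $\PP^1$. We prove that its Kuznetsov component $\Ku(X)$ determines the birational class of $X$, unless $\Ku(X)$ is fractional Calabi--Yau or the discriminant curve lies in fibers of a genus one fibration. The second exception is necessary: the derived category of a Dolgachev surface can be the Kuznetsov component of arbitrarily many pairwise non-birational conic bundles. As applications, $\Ku(X)$ is a complete birational invariant for conic bundles with sufficiently positive smooth discriminant, and it decides the rationality of every standard conic bundle over a rational surface.
\end{abstract}

\maketitle

\section{Introduction}
Let $\pi\colon X\to B$ be a Mori fiber space with $X$ and $B$ smooth and projective. There is a semi-orthogonal decomposition
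$$D^b(X)=\langle \Ku(X),\pi^*D^b(B)\rangle,\qquad \Ku(X)=\{E\mid R\pi_*E=0\},$$
and we call $\Ku(X)$ the Kuznetsov component of the fibration. If $B$ is a point, one usually removes further exceptional objects. One expects this category to remember much of the birational geometry of $X$. In dimension four the expectation has serious limits \cite{LZZ}. In dimension three it has been tested mainly on Fano threefolds. We first recall what is known and which methods we use.

\subsection{Fano threefolds and fractional Calabi--Yau components}
A cubic threefold is determined by its Kuznetsov component \cite{BMMS}, and a general Gushel--Mukai threefold is determined up to birational equivalence \cite{JLLZ}; see \cite{PS} for a survey. Recent results cover hypersurfaces \cite{LZ26}, general nodal Gushel--Mukai threefolds \cite{GRZ} and some Fano double covers of higher Picard rank \cite{JM}. In dimension three, each of these theorems concerns finitely many deformation families.

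\subsection{Clifford algebras and fibrations}
Conic bundles and del Pezzo fibrations form infinitely many families. The Kuznetsov component of a conic bundle is the derived category of a sheaf of even Clifford algebras \cite{Kuz08}. Bernardara and Bolognesi \cite{BB} used it to characterize rationality over minimal rational surfaces. For surfaces over a non-closed field, birational invariants were extracted from the derived category in \cite{AB,BD}, and Elagin \cite{Ela} recovered a quartic del Pezzo surface from its Kuznetsov component.

\subsection{Hochschild--Serre algebra and supports of kernels}
The Hochschild--Serre algebra of a smooth and proper dg category with Serre functor $S$ is
$$\bigoplus_{m,n\in\ZZ}\Hom(\Id,S^m[n]).$$
Lin and Zhang found the Jacobian ring of a hypersurface inside it \cite{LZ23a}, and used its multiplication to separate quartic double solids from Gushel--Mukai threefolds \cite{LZ23b}. For a fibration, we show that it contains the section ring of a line bundle $M$ on the base. If $M$ or $M^{-1}$ is ample, this recovers the base, as in \cite{BO}. Otherwise we study the support of the kernel of an equivalence. Here we follow the arguments of Bridgeland--Maciocia \cite{BM} and Kawamata \cite{Kaw} for commutative surfaces.

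\subsection{The birational categorical Torelli problem}
Threefolds are defined over $\CC$. Equivalences between their Kuznetsov components are always of Fourier--Mukai type, that is, dg equivalences.

\begin{defn}\label{def_standard}
A \emph{standard fibration} is a flat morphism $\pi\colon X\to B$ from a smooth projective threefold, of one of the following kinds.
\begin{enumerate}
\item A standard conic bundle: $B$ is a smooth rational surface, the fibers are plane conics, and $\rho(X/B)=1$. We write $\Delta\subset B$ for the discriminant curve, and put $e=2$.
\item A del Pezzo fibration of degree $3$, $2$ or $1$: $B=\PP^1$, the fibers are integral, and $X$ is a hypersurface of relative degree $e=3$, $4$ or $6$ in a weighted projective bundle with weights $(1,1,1,1)$, $(1,1,1,2)$ or $(1,1,2,3)$, missing the orbifold points.
\end{enumerate}
\end{defn}

The second kind includes all smooth Mori fiber spaces over $\PP^1$ of degree at most three \cite{Mori,Fuj}. Those of degree four are birational to conic bundles, and those of higher degree are rational.

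In both cases $X$ is a divisor of relative degree $e$ in a bundle $\mathbf P\to B$ whose weights add up to $e+1$. So there is a line bundle $M$ on $B$ whose pullback to $\mathbf P$ is
$$\oh_{\mathbf P}\bigl((e+1)X+eK_{\mathbf P}\bigr).$$
For a conic bundle $M=\oh_B(2K_B+\Delta)$.

We say that $X$ is of \emph{Calabi--Yau type} if $M$ is trivial. This happens exactly when $\Ku(X)$ is fractional Calabi--Yau. We say that $X$ is of \emph{elliptic type} if it is a conic bundle and there is a morphism $B\to\PP^1$ whose general fiber is a genus one curve disjoint from $\Delta$.

\begin{ques}\label{ques_torelli}
Are standard fibrations with equivalent Kuznetsov components birational?
\end{ques}

\subsection{Main Results}

\begin{thm}\label{thm_main}
Let $X$ and $X'$ be standard fibrations with $\Ku(X)\simeq\Ku(X')$. If $X$ is neither of Calabi--Yau type nor of elliptic type, then $X$ and $X'$ are birational.
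\end{thm}

There is no generality assumption. For example, the theorem applies to every standard conic bundle over $\PP^2$ with $\deg\Delta\neq6$. It also applies to every smooth divisor of bidegree $(k,3)$ in $\PP^1\times\PP^3$ with $k\geq1$, where $M=\oh(4k-6)$.

For conic bundles, an equivalence need not come from a birational map of the bases. When it does not, we build the birational map as a chain of Sarkisov links, selected by a Euclidean algorithm.

For elliptic type the answer to Question~\ref{ques_torelli} is negative.

\begin{thm}\label{thm_counter}
For every prime $q\geq5$ there are a Dolgachev surface $D$ of type $(2,q)$ and $(q-1)/2$ pairwise non-birational standard conic bundles of elliptic type whose Kuznetsov components are all equivalent to $D^b(D)$.
\end{thm}

Combining our results with Sarkisov's rigidity theorem \cite{Sar}, and with the recent proof of Shokurov's conjecture \cite{CKPZ}, we obtain the following.

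\begin{cor}\label{cor_main}
Let $X\to B$ and $X'\to B'$ be standard conic bundles over rational surfaces.
\begin{enumerate}
\item Suppose that $\Delta,\Delta'$ are smooth, that $2K_B+\Delta$ and $2K_{B'}+\Delta'$ are ample, and that $|4K_B+\Delta|\neq\emptyset$. Then $X$ and $X'$ are birational if and only if $\Ku(X)\simeq\Ku(X')$.
\item $X$ is rational if and only if $\Hom(\Id,S_{\Ku(X)}^2[-4])=0$ and the polarized intermediate Jacobian of $\Ku(X)$ is a product of Jacobians of curves.
\end{enumerate}
\end{cor}

Part (1) applies to smooth plane discriminants of degree at least $12$. Part (2) includes the Calabi--Yau and elliptic types. We do not settle Question~\ref{ques_torelli} for Calabi--Yau type.

\subsection{Organization of the paper}
Section~\ref{sec_HS} computes the part of the Hochschild--Serre algebra that we need. Section~\ref{sec_surfaces} proves two reconstruction results for surfaces over $\CC(t)$. Theorem~\ref{thm_main} and Corollary~\ref{cor_main} are proved in Section~\ref{sec_torelli}, and Theorem~\ref{thm_counter} in Section~\ref{sec_elliptic}.

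\section{Hochschild--Serre algebra of a standard fibration}\label{sec_HS}
Functors are derived, and morphisms of functors are morphisms of kernels. We suppress $\pi^*$ on line bundles. Objects attached to $X'$ carry a prime.

\begin{lem}\label{lem_serre}
For a standard fibration, $S_{\Ku(X)}^{\,e}\cong(-\otimes M)[3e-2]$.
\end{lem}

\begin{proof}
Regard $\mathbf P$ as a smooth stack, with $L=\oh_{\mathbf P}(1)$. Its derived category has a rectangular Lefschetz decomposition of length $e+1$ with respect to $L$, with block $D^b(B)$. The inclusion of $X$ gives a spherical functor, whose twist on $D^b(X)$ is $T=(-\otimes\oh(-X))[2]$. In this situation \cite[Theorem 3.5]{Kuz19} states that
$$S_{\Ku(X)}^{\,e}\cong\rho^{-(e+1)}\circ\sigma^{e},\qquad \rho=T\circ L^e,\quad \sigma=S_X\circ T\circ L^{e+1}.$$
Here $\rho$ is the tensor product with $L^e(-X)[2]$, and $\sigma$ is the tensor product with $L^{e+1}(K_{\mathbf P})[5]$. The formula follows.
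\end{proof}

\begin{prop}\label{prop_ring}
For every line bundle $N$ on $B$, multiplication by sections gives an isomorphism $H^0(B,N)\cong\Hom(\Id_{\Ku(X)},-\otimes N)$. In particular
$$\bigoplus_{j\in\ZZ}\Hom\bigl(\Id,S_{\Ku(X)}^{\,ej}[(2-3e)j]\bigr)\cong\bigoplus_{j\in\ZZ}H^0(B,M^j).$$
\end{prop}

\begin{proof}
Put $W=X\times_BX$. The projection onto $\Ku(X)$ is the cone of $\pi^*\pi_*\to\Id$. Its kernel is $I[1]$, where $I\subset\oh_W$ is the ideal of the diagonal. So we must compute $\Hom(I,I\otimes N)$.

The scheme $W$ is an irreducible local complete intersection of dimension at least four. It is smooth at $(x_1,x_2)$ unless both points are critical for $\pi$, and such pairs form a set of dimension at most two. Hence $W$ is normal, and $\mathcal End(I)=\oh_W$. Therefore $\Hom(I,I\otimes N)=H^0(W,N)=H^0(B,N)$.
\end{proof}

As $\Pic B$ is torsion free, it follows that $\Ku(X)$ is fractional Calabi--Yau exactly when $M$ is trivial.

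\begin{cor}\label{cor_intertwine}
Let $\Phi\colon\Ku(X')\to\Ku(X)$ be an equivalence. Then $e=e'$ and $\Phi\circ(-\otimes M')\cong(-\otimes M)\circ\Phi$. There is an isomorphism of graded rings
$$\psi\colon\bigoplus_{j\in\ZZ} H^0(B',M'^j)\longrightarrow\bigoplus_{j\in\ZZ} H^0(B,M^j)$$
such that $\Phi$ takes multiplication by $s$ to multiplication by $\psi(s)$. In particular $M$ is trivial if and only if $M'$ is.
\end{cor}

\begin{proof}
Equivalences commute with Serre functors. Apply the $ee'n$-th power of the Serre functor to an object $E\neq0$. Lemma~\ref{lem_serre} gives
$$\Phi(E\otimes M'^{en})[(3e'-2)en]\cong\Phi(E)\otimes M^{e'n}[(3e-2)e'n].$$
Since $\Phi$ has bounded cohomological amplitude, letting $n\to\infty$ gives $e=e'$. Lemma~\ref{lem_serre} now yields the isomorphism of functors. Conjugating by its iterates and using Proposition~\ref{prop_ring}, we get $\psi$. Finally, $M$ is trivial exactly when both $M$ and $M^{-1}$ have nonzero sections.
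\end{proof}

We use the notation $\Ku$ for the kernel of the pushforward also for conic bundles, conics and del Pezzo surfaces over other fields. Three standard facts will be needed.

\begin{enumerate}
\item[(F1)] Let $X\to B\to T$ be surjective with $T$ a variety, and let $X_\eta$ be the generic fiber over $T$. Then $\Ku(X_\eta)$ is the Verdier quotient of $\Ku(X)$ by the objects whose support does not dominate $T$. Indeed, this holds for $D^b$, and the projection onto $\Ku$ commutes with restriction to $X_\eta$.
\item[(F2)] For a flat conic bundle with even Clifford algebra $\Lambda$, there is a $B$-linear Fourier--Mukai equivalence $\Ku\simeq D^b(B,\Lambda)$; see \cite[Theorem 4.2]{Kuz08}, and \cite{ABB} for general base fields. The generic fiber of $\Lambda$ is the quaternion algebra of the generic conic.
\item[(F3)] Let $V$ be a variety over $k$, and let $l/k$ be finite Galois. Pushforward identifies $D^b(V_l)$ with the category of objects $E\in D^b(V)$ endowed with a $k$-algebra map $l\to\End(E)$ \cite{Bal}. Hence a $k$-linear equivalence $\Ku(V')\simeq\Ku(V)$ induces an $l$-linear equivalence $\Ku(V'_l)\simeq\Ku(V_l)$ commuting with shifts and with $\mathrm{Gal}(l/k)$.
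\end{enumerate}

Call an object of the Kuznetsov component of a conic bundle \emph{torsion} if its support does not dominate the base.

\begin{lem}\label{lem_torsion}
Suppose that a $k$-linear equivalence between the Kuznetsov components of two conic bundles over $k$ identifies the torsion objects. Then the total spaces are birational over $k$.
\end{lem}

\begin{proof}
By (F1) and (F2), the derived categories of the two generic quaternion algebras are $k$-linearly equivalent. The endomorphism ring of an indecomposable object is the underlying division algebra. So there is a $k$-isomorphism of the function fields of the bases which matches the Brauer classes. A conic is determined by its Brauer class.
\end{proof}

\section{Kuznetsov components of surfaces over a function field}\label{sec_surfaces}
In this section $k=\CC(t)$, and equivalences are only assumed exact and $k$-linear. For an object $E$ on a surface $V$, let $r(E)$ be its rank and put $d(E)=-K_V\cdot c_1(E)$. Riemann--Roch gives
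\begin{equation}\label{eq_skew}
\chi(E,G)-\chi(G,E)=r(E)d(G)-r(G)d(E).
\end{equation}

\subsection{Del Pezzo surfaces}
For a del Pezzo surface $\Ku(V)=\oh_V^\perp$. The degree four analogue of the next statement is Elagin's theorem \cite{Ela}.

\begin{prop}\label{prop_dP}
Let $V,V'$ be del Pezzo surfaces over $k$ of the same degree $\delta\leq3$. If $\Ku(V')\simeq\Ku(V)$, then $V'\cong V$.
\end{prop}

\begin{proof}
Choose a finite Galois extension $l/k$ over which both surfaces have points and all their $(-1)$-curves are defined. Let $\Phi$ be the equivalence, and $\Phi_l$ its extension given by (F3). The map $(r,c_1)$ identifies $K_0(\Ku(V_l))$ with $\ZZ\oplus\Pic V_l$. The Euler form on this group is nondegenerate, so $\Phi_l$ induces a Galois equivariant isometry $g$ of Grothendieck groups.

By \eqref{eq_skew}, the surjection $(r,d)\colon K_0(\Ku(V_l))\to\ZZ^2$ is the quotient by the radical of the skew part of $\chi$. So $g$ induces an element $\bar g\in\mathrm{SL}_2(\ZZ)$. The inverse Serre functor of $\Ku(V)$ sends $E$ to the left mutation of $E(-K_V)[-2]$ through $\oh_V$. Since $\chi(E(-K_V))=d(E)+\delta r(E)$, it acts on $\ZZ^2$ by
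$$A=\begin{pmatrix}1-\delta&-1\\ \delta&1\end{pmatrix}.$$
This matrix has order $6$, $4$ or $3$, so its centralizer in $\mathrm{SL}_2(\ZZ)$ is generated by $A$ and $-1$. The element $\bar g$ lies in this centralizer. After composing $\Phi$ with a shift and a power of the Serre functor, we may assume that $\bar g=1$.

We have $\chi((r,D),(0,C))=-D\cdot C$. Therefore $g$ restricts, on classes of rank zero, to a Galois equivariant isometry $\gamma\colon\Pic V'_l\to\Pic V_l$. It satisfies $\gamma(K_{V'})=K_V$, because $g$ preserves $d$. The same formula then shows that $g(r,D)=(r,\gamma D)$ for all $(r,D)$.

Write $V'_l$ as the blow-up of $\PP^2$ at $9-\delta$ points $p_i'$, with hyperplane class $H'$ and exceptional curves $E'_i$. The classes $H=\gamma H'$ and $E_i=\gamma E'_i$ present $V_l$ as the blow-up of $\PP^2$ at points $p_i$. The line bundles
$$\oh(-2H'),\qquad \oh(E'_i-2H'),\qquad \oh(-H')$$
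lie in $\Ku(V'_l)$. On a del Pezzo surface, an exceptional object of nonzero rank is a shift of a vector bundle \cite{KO}. So $\Phi_l$ sends these line bundles to shifts of $\oh(-2H)$, $\oh(E_i-2H)$ and $\oh(-H)$. The shifts agree, because the morphisms from the first bundle to the others are nonzero and concentrated in degree zero.

Thus $\Phi_l$ gives an isomorphism $H^0(\oh(H'))\cong H^0(\oh(H))$. The maps $\oh(-2H)\to\oh(-H)$ which factor through $\oh(E_i-2H)$ are the linear forms vanishing at $p_i$. So we get an isomorphism of planes taking each $p_i$ to $p_i'$, and hence an isomorphism $u\colon V_l\to V'_l$ with $u^*=\gamma$.

An automorphism of $V_l$ acting trivially on $\Pic V_l$ descends to $\PP^2$ and fixes four points in general position, so it is the identity. Hence $u$ is determined by $\gamma$. It is therefore Galois invariant, and descends to $k$.
\end{proof}

\subsection{Conic bundles with four singular fibers}
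A \emph{quartic conic bundle} is a conic bundle $V\to\PP^1_k$ such that $V$ is a smooth projective surface with $K_V^2=4$. Equivalently, it has four singular geometric fibers. We do not assume relative minimality. Let $F$ be the class of a fiber. By Tsen's theorem, the smooth fibers over $k$-points are isomorphic to $\PP^1_k$, so $V(k)$ is dense.

An object $E\in\Ku(V)$ satisfies
\begin{equation}\label{eq_fiberdegree}
\chi(E)=0,\qquad c_1(E)\cdot F=-r(E).
\end{equation}
The autoequivalence $-\otimes\oh(F)$ acts by $(r,d)\mapsto(r,d+2r)$.

It is known that Sarkisov links between conic bundles preserve the Kuznetsov component \cite{BD}. We need their effect on $(r,d)$, so we give the proofs.

\begin{lem}\label{lem_elm}
Let $V_1$ be the elementary transform of $V$ at a $k$-point of a smooth fiber. There is an equivalence $\Ku(V)\simeq\Ku(V_1)$ acting by $(r,d)\mapsto(r,d-r)$.
\end{lem}

\begin{proof}
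Let $b\colon\widetilde V\to V$ and $b_1\colon\widetilde V\to V_1$ be the two blow-ups, with exceptional curves $\ell$ and $\ell_1$. Then $\ell+\ell_1$ is a fiber of $\widetilde V\to\PP^1_k$. Inside $\Ku(\widetilde V)$, the blow-up formula gives
$$b^*\Ku(V)={}^\perp\oh_\ell(-1),\qquad b_1^*\Ku(V_1)={}^\perp\oh_{\ell_1}(-1).$$
For $G\in\Ku(\widetilde V)$ we have $\Hom^\bullet(\oh_{\ell+\ell_1},G)=0$. The exact sequence $0\to\oh_{\ell_1}(-1)\to\oh_{\ell+\ell_1}\to\oh_\ell\to0$ and Serre duality give
\begin{align*}
\Hom^\bullet(\oh_{\ell_1}(-1),G)=0&\iff\Hom^\bullet(\oh_\ell,G)=0\\
&\iff\Hom^\bullet(G,\oh_\ell(-1))=0.
\end{align*}
So $b^*\Ku(V)$ and $b_1^*\Ku(V_1)$ are the two orthogonals of the exceptional object $\oh_{\ell_1}(-1)$, and mutation through it is an equivalence between them. By \eqref{eq_fiberdegree}, $\chi(b^*E,\oh_{\ell_1}(-1))=r(E)$. So the mutation subtracts $r(E)\ell_1$ from $c_1$. Since $-K_{\widetilde V}\cdot\ell_1=1$, the claim follows.
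\end{proof}

\begin{lem}\label{lem_general}
For every sufficiently large $N$, a suitable sequence of $N$ such elementary transformations turns $V$ into a del Pezzo surface.
\end{lem}

\begin{proof}
Over $\bar k$ there are sixteen ways to contract one component of each singular fiber. Each gives a Hirzebruch surface $\mathbb F_n$. An elementary transformation at a point lying on none of their negative sections replaces each $n$ by $|n-1|$. So after sufficiently many steps, all sixteen values satisfy $n\leq1$.

At that stage every section has self-intersection at least $-1$, as one sees by contracting the components that it does not meet. Changing one contracted component changes $n$ by one, so some choice has $n=0$. Thus the surface is the blow-up of $\PP^1\times\PP^1$ at four points in distinct fibers. By the bound on sections, no two of the points lie on a ruling, and the four do not lie on a curve of bidegree $(1,1)$. So the surface is del Pezzo.
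\end{proof}

\begin{lem}\label{lem_switch}
Suppose that $V$ is a del Pezzo surface. Let $V^+$ be the same surface with the conic bundle structure given by $F^+=-K_V-F$. There is an equivalence $\Ku(V)\simeq\Ku(V^+)$ which takes an object with invariants $(r,d)$ to an object of rank $-(d+r)$.
\end{lem}

\begin{proof}
Start from $D^b(V)=\langle\Ku(V),\oh,\oh(F)\rangle$. Moving $\oh(F)$ to the far left gives $D^b(V)=\langle\oh(-F^+),\Ku(V),\oh\rangle$. So left mutation through $\oh(-F^+)$ identifies $\Ku(V)$ with $\langle\oh(-F^+),\oh\rangle^\perp=\Ku(V^+)$. By \eqref{eq_fiberdegree}, the image of $E$ has rank
$$r-\chi(E(F^+))=-c_1(E)\cdot F^+=-(d+r).\qedhere$$
\end{proof}

The next argument resembles the reduction of slopes on tubular curves \cite{LM}.

\begin{prop}\label{prop_quartic}
Quartic conic bundles with equivalent Kuznetsov components are birational over $k$.
\end{prop}

\begin{proof}
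Let $\Phi\colon\Ku(V')\to\Ku(V)$ be an equivalence. Let $E'$ be the sheaf $\oh(-1)$ on a smooth fiber of $V'$ over a $k$-point, so that $r(E')=0$ and $d(E')=2$. Put $E=\Phi(E')$, $r=r(E)$ and $d=d(E)$. We argue by induction on $|r|$.

Suppose that $r=0$. Then \eqref{eq_skew} gives $d\cdot r(\Phi G)=2r(G)$ for all $G\in\Ku(V')$. Some $G$ has nonzero rank, so $d\neq0$. Hence $\Phi$ identifies the objects of rank zero. The Clifford algebras are hereditary orders on $\PP^1_k$, so every object is a direct sum of shifts of indecomposable modules. Such a summand has rank zero exactly when it is torsion. So $\Phi$ identifies the torsion objects, and Lemma~\ref{lem_torsion} applies.

Suppose that $r\neq0$. Choose $m\in\ZZ$ with $|d+mr+r|\leq|r|/2$. Write $m=2j-N$ with $N$ large. Perform $N$ elementary transformations as in Lemma~\ref{lem_general}, tensor by $\oh(jF)$, and pass to the second conic bundle structure. We obtain a quartic conic bundle birational to $V$. By Lemmas~\ref{lem_elm} and~\ref{lem_switch}, its Kuznetsov component is equivalent to $\Ku(V')$ by a functor which takes $E'$ to an object of rank $-(d+mr+r)$. The induction hypothesis finishes the proof.
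\end{proof}

\section{Birational categorical Torelli theorem}\label{sec_torelli}
By Corollary~\ref{cor_intertwine}, standard fibrations with equivalent Kuznetsov components have the same $e$. So Theorem~\ref{thm_main} follows from Theorems~\ref{thm_dP} and~\ref{thm_conic} below.

\begin{thm}\label{thm_dP}
Let $X,X'$ be del Pezzo fibrations as in Definition~\ref{def_standard}, with $X$ not of Calabi--Yau type. If $\Ku(X')\simeq\Ku(X)$, then the generic fibers are isomorphic over an automorphism of $\PP^1$.
\end{thm}

\begin{proof}
Choose the sign so that $N=M^{\pm1}$ is ample. By Corollary~\ref{cor_intertwine}, $N'=M'^{\pm1}$ is ample for the same sign, and $\psi$ induces an isomorphism between the function fields of the bases.

An object $E$ is supported on finitely many fibers exactly when some nonzero section $s$ of a power $N^j$ induces the zero map $E\to E\otimes N^j$. So the equivalence identifies these objects. By (F1) it descends to an equivalence $\Ku(X'_\eta)\simeq\Ku(X_\eta)$. This functor takes multiplication by $s_1/s_2$ to multiplication by $\psi(s_1)/\psi(s_2)$, so it is linear over the function field. Now apply Proposition~\ref{prop_dP}.
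\end{proof}

For a conic bundle we identify $\Ku(X)$ with $D^b(B,\Lambda)$, and supports are taken in $B$. The Serre functor is $\tau[2]$, where $\tau=-\otimes_\Lambda\mathcal Hom(\Lambda,\omega_B)$ is an exact autoequivalence of the category of modules.

We recall the local structure of $\Lambda$ at a point $x\in B$. Write $R=\widehat\oh_{B,x}$.
\begin{itemize}
\item If $x\notin\Delta$, then $\Lambda$ is Azumaya at $x$. There is one simple module $k_x$ at $x$.
\item If $x$ is a smooth point of $\Delta=\{t=0\}$, then $\widehat\Lambda_x\cong\left(\begin{smallmatrix}R&R\\ tR&R\end{smallmatrix}\right)$. There are two simple modules, and $\tau$ exchanges them.
\item If $x$ is a node of $\Delta$, then the fiber is a double line and $\widehat\Lambda_x$ is a local ring.
\end{itemize}
In all cases $\tau$ is transitive on the simple modules at $x$. Moreover $\widehat\Lambda_x$ has finite global dimension, because $X$ is smooth.

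\begin{lem}\label{lem_meet}
Let $E,G\in D^b(B,\Lambda)$ with $\tau G\cong G$. If $\supp E\cap\supp G$ is finite and nonempty, then $\Hom^\bullet(E,G)\neq0$.
\end{lem}

\begin{proof}
The complex $R\mathcal Hom_\Lambda(E,G)$ has finite support. It suffices to show that its completion at a common point $x$ of the supports is nonzero.

Represent the completions of $E$ and $G$ by bounded complexes of projective $\widehat\Lambda_x$-modules whose differentials vanish modulo the radical. Let $E^a$ be the lowest nonzero term of the first, and $G^b$ the highest nonzero term of the second. The top cohomology of the second complex is $\tau$-invariant, so every simple module at $x$ is a quotient of $G^b$. Hence there is a map $E^a\to G^b$ which is nonzero modulo the radical. It is a chain map, by the choice of $a$ and $b$. It is not null-homotopic, since null-homotopic maps vanish modulo the radical.
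\end{proof}

\begin{thm}\label{thm_conic}
Let $X\to B$ and $X'\to B'$ be standard conic bundles over rational surfaces, with $X$ neither of Calabi--Yau type nor of elliptic type. If $\Ku(X')\simeq\Ku(X)$, then $X$ and $X'$ are birational.
\end{thm}

\begin{proof}
The equivalence $\Phi\colon D^b(B',\Lambda')\to D^b(B,\Lambda)$ is given by a complex $P$ of bimodules on $B\times B'$. Let $Z$ be its support. The kernel of $\Phi^{-1}$ is a twist of the dual of $P$, and has the same support. Write $Z_y\subset B$ and $Z^x\subset B'$ for the fibers of $Z$ over $y\in B'$ and $x\in B$.

\emph{Step 1: the fibers of $Z$.}
By Corollary~\ref{cor_intertwine}, we have $P\otimes M\cong P\otimes M'$, and both line bundles are nontrivial. So the derived restriction of $P$ to $B\times\{y\}$ is invariant under $-\otimes M$. As $\Pic B$ is torsion free, comparing determinants shows that its cohomology sheaves have rank zero. Thus $Z_y\neq B$ for every $y$. Likewise $Z^x\neq B'$ for every $x$. Consequently:
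\begin{enumerate}
\item[(a)] Given a finite subset of $B$, the set $Z_y$ misses it for general $y$.
\end{enumerate}
For $y\notin\Delta'$ we have $Z_y=\supp\Phi(k_y)$. This set is nonempty and connected, because $\End(k_y)=\CC$. The object $\Phi(k_y)$ is $\tau$-invariant, so Lemma~\ref{lem_meet} gives:
\begin{enumerate}
\item[(b)] If $y\notin\Delta'\cup\supp G$, then $\supp\Phi(G)\cap Z_y$ is empty or infinite.
\end{enumerate}
The same statements hold for $\Phi^{-1}$. Note that $\dim Z$ is $2$ or $3$.

\emph{Step 2: the case $\dim Z=2$.}
For general $y$ the set $Z_y$ is a single point $\varphi(y)$. So exactly one component of $Z$ dominates $B'$, and it is the graph of a rational map $\varphi\colon B'\dashrightarrow B$. By (b), applied to $G=k_{y'}$, the map $\varphi$ is injective on a dense open set. Hence its graph dominates $B$. By symmetry it is the only component of $Z$ dominating $B$. It follows that $\Phi$ and $\Phi^{-1}$ preserve torsion objects, and Lemma~\ref{lem_torsion} applies.

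\emph{Step 3: fibrations in the case $\dim Z=3$.}
A three-dimensional component $W$ of $Z$ dominates both factors, by Step 1. Fix a general $y_0\in B'$, and choose a point on each component of $Z_{y_0}$. For general $y$, the set $Z_y$ misses these points by (a). So $Z_y\cap Z_{y_0}$ is finite, and hence empty by (b).

The effective divisors $W_y$ and $W_{y_0}$ are therefore disjoint. They are algebraically equivalent, hence linearly equivalent on the rational surface $B$. So they span a base point free pencil. Let $f\colon B\to\PP^1$ be the fibration given by its Stein factorization.

For general $y$, the connected curve $Z_y$ is disjoint from a fiber of $f$, so it lies in a fiber. By (a) it is a smooth fiber $C$, and it differs from any prescribed finite set of fibers. Some cohomology sheaf $\mathcal H$ of $\Phi(k_y)$ has support $C$, and $\mathcal H\otimes M\cong\mathcal H$. Comparing Euler characteristics gives $M\cdot C=0$, that is,
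$$4g(C)-4+\Delta\cdot C=0.$$
As $X$ is not of elliptic type, $C$ is rational and $\Delta\cdot C=4$.

In the same way we get $f'\colon B'\to\PP^1$ such that $Z^x$ is a general fiber $C'$ of $f'$ for general $x$. Either $C'$ is rational with $\Delta'\cdot C'=4$, or it has genus one and $\Delta'\cdot C'=0$.

\emph{Step 4: passing to the generic fibers.}
Call an object vertical if it is supported on finitely many fibers of $f$, respectively $f'$. Let $G\in D^b(B',\Lambda')$ be vertical. For general $x$, its support is disjoint from $Z^x=\supp\Phi^{-1}(k_x)$. So $\Hom^\bullet(\Phi G,k_x)=0$, and $\supp\Phi(G)\neq B$. If $\supp\Phi(G)$ contained a curve dominating $\PP^1$, it would meet a general $Z_y$ in a finite nonempty set, contradicting (b). So $\Phi(G)$ is vertical. The same argument applies to $\Phi^{-1}$.

Let $V$ and $V'$ be the generic fibers of $X\to\PP^1$ and $X'\to\PP^1$, defined over the function fields $k$ and $k'$. They are conic bundles over the generic fibers $C_\eta$ and $C'_\eta$ of $f$ and $f'$. By (F1) we get a $\CC$-linear equivalence
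$$\overline\Phi\colon\Ku(V')=D^b(C'_\eta,\Lambda')\longrightarrow D^b(C_\eta,\Lambda)=\Ku(V).$$

We claim that $\overline\Phi$ is linear over an isomorphism $k'\cong k$. An element of $k'$ gives an endomorphism $z$ of the identity functor of $\Ku(V)$, commuting with shifts. Fix an ample line bundle on $C_\eta$. On the right module $\Lambda(-n)$, the transformation $z$ is left multiplication by some $z_n\in H^0(C_\eta,\Lambda)$. Naturality gives $z_0u=uz_n$ for all $u\in H^0(C_\eta,\Lambda(n))$.

Let $n$ be large. Taking $u$ central and nonzero shows that $z_n=z_0$. Taking all $u$ then shows that $z_0$ is central, so $z_0\in k$. Every module is a quotient of a sum of copies of some $\Lambda(-n)$ with $n$ large. Every object is a sum of shifts of modules, as $\Lambda$ is hereditary on $C_\eta$. So $z$ is multiplication by $z_0$. This defines a homomorphism $k'\to k$, and the same argument for $\overline\Phi^{-1}$ gives its inverse.

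\emph{Step 5: conclusion.}
By Tsen's theorem $C_\eta\cong\PP^1_k$, so $V$ is a quartic conic bundle. After a finite extension of $k$, the category $\Ku(V)$ contains an exceptional object, namely $\oh(-1)$ on a component of a singular fiber. By (F3) the same is true of $\Ku(V')$.

If $C'$ had genus one, then $\Lambda'$ would be Azumaya on $C'_\eta$. Serre duality would give $\Ext^1(E,E)\cong\Hom(E,E)^*\neq0$ for all $E\neq0$, over every extension of $k$. This is a contradiction, so $V'$ is also a quartic conic bundle. By Proposition~\ref{prop_quartic}, $V$ and $V'$ are birational over $k$. Hence $X$ and $X'$ are birational.
\end{proof}

For the converse direction we use Sarkisov's theorem \cite{Sar}; see also \cite{Pro}. It states that if $|4K_B+\Delta|\neq\emptyset$, then every birational map from the standard conic bundle $X\to B$ to another one $X'\to B'$ covers a birational map $B\dashrightarrow B'$.

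\begin{lem}\label{lem_square}
Let $X,X'$ be birational standard conic bundles with smooth discriminants, and suppose that $|4K_B+\Delta|\neq\emptyset$. Then there is a birational map $\varphi\colon B\dashrightarrow B'$ which identifies the generic conics, maps $\Delta$ birationally onto $\Delta'$, and identifies $H^0(B,M^j)$ with $H^0(B',M'^j)$ for all $j\geq0$.
\end{lem}

\begin{proof}
Sarkisov's theorem gives $\varphi$. Let $\widetilde B$ be a smooth surface resolving it. Each component of $\Delta$ or $\Delta'$ has a connected \'etale double cover, so it is not rational. Hence the strict transforms of $\Delta$ and $\Delta'$ coincide: both equal the union $\widetilde\Delta$ of the non-rational curves along which the Brauer class ramifies.

Since $\Delta$ is smooth, $2K_{\widetilde B}+\widetilde\Delta$ is the pullback of $2K_B+\Delta$ plus an effective exceptional divisor. The same holds for $B'$. This identifies the spaces of sections.
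\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
(1) If $M$ is ample, then $X$ is of neither exceptional type. So one implication follows from Theorem~\ref{thm_conic}.

Conversely, let $X$ and $X'$ be birational. As $M$ and $M'$ are ample, the map $\varphi$ of Lemma~\ref{lem_square} is an isomorphism. So $\Lambda$ and $\Lambda'$ are maximal orders on $B$ in the same quaternion algebra. Let $Q$ be the reflexive hull of the bimodule $\Lambda'\Lambda$.

The sheaf $Q$ is locally free over $\oh_B$. It is therefore locally projective over both orders, because $\left(\begin{smallmatrix}R&R\\ tR&R\end{smallmatrix}\right)$ is the skew group algebra of the regular ring $R[\sqrt t]$ with $\mu_2$. Moreover $Q$ is an invertible bimodule in codimension one, as the orders are maximal. Its two Morita maps are thus maps of vector bundles which are isomorphisms in codimension one, so they are isomorphisms. Hence $\Ku(X)\simeq\Ku(X')$.

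(2) By \cite{CKPZ}, $X$ is rational if and only if $|2K_B+\Delta|=\emptyset$ and $J(X)$ is a product of Jacobians as a principally polarized abelian variety. Proposition~\ref{prop_ring} gives
$$H^0(B,2K_B+\Delta)\cong\Hom(\Id,S_{\Ku(X)}^2[-4]).$$
Since $B$ has a full exceptional collection, $K_1^{\mathrm{top}}(\Ku(X))=K_1^{\mathrm{top}}(X)$. Modulo torsion, the Chern character identifies this group with $H^3(X,\ZZ)$, compatibly with the Hodge structures and the pairings. So $J(\Ku(X))\cong J(X)$ as polarized abelian varieties, exactly as in \cite[Lemma 3.9]{JLLZ}.
\end{proof}

\section{Conic bundles of elliptic type and Dolgachev surfaces}\label{sec_elliptic}
Fix a prime $q\geq5$ and put $k=\CC(t)$. Let $J\to\PP^1$ be a rational elliptic surface with a section and twelve nodal fibers. The automorphisms of $\PP^1$ preserving its $j$-function form a finite group. Choose coordinates so that the fibers over $0$ and $\infty$ are smooth, and so that $0$ has trivial stabilizer in this group.

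By Ogg--Shafarevich theory, $H^1(k,J_\eta)$ is the direct sum of the corresponding local groups \cite[Chapter V]{CD}. Choose a class $\xi$ whose local invariant has order $2$ at $0$, has order $q$ at $\infty$, and vanishes elsewhere. For $b$ prime to $2q$, let $D_b\to\PP^1$ be the relatively minimal model of the torsor $b\xi$. It is a Dolgachev surface of type $(2,q)$. Its two multiple fibers have smooth reductions, and its other fibers are integral.

The multisection index of $D_1$ has the same prime factors as the order $2q$ of $\xi$. By Bridgeland's theorem \cite{Bri}, the relative Picard surface of any degree prime to this index is derived equivalent to $D_1$. Thus
\begin{equation}\label{eq_bridgeland}
D^b(D_b)\simeq D^b(D_1).
\end{equation}

We now take the relative Picard surface of degree two, which is not a fine moduli space. The construction is an orbifold version of the twisted equivalences of \cite{Cal}. A related link between Enriques surfaces and Artin--Mumford double solids appears in \cite{IK}.

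\begin{prop}\label{prop_dolgachev}
Let $B_b\to\PP^1$ be the relatively minimal model of the torsor $2b\xi$. Then $B_b$ is rational. There is a standard conic bundle $X_b\to B_b$, whose discriminant is the fiber over $0$, such that $\Ku(X_b)\simeq D^b(D_b)$.
\end{prop}

\begin{proof}
Write $D=D_b$ and $B=B_b$. The surface $B$ has one multiple fiber $qF_0$, and $\chi(\oh_B)=1$. The canonical bundle formula gives $K_B=-F_0$. So $B$ is rational by Castelnuovo's criterion.

Let $\mathcal T$ be the orbifold $\PP^1$ with stabilizers $\mu_2$ at $0$ and $\mu_q$ at $\infty$. The fibration lifts to a flat morphism $D\to\mathcal T$ whose geometric fibers are integral curves of arithmetic genus one. Over the two orbifold points the fibers are smooth, and the stabilizers act on them freely, by translations. Let $\mathcal B\to\mathcal T$ be the relative moduli space of torsion free sheaves of rank one and degree two.

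\'Etale locally on $\mathcal T$, the fibration has a section. There $\mathcal B$ is isomorphic to $D$, and there is a universal sheaf $\mathcal U$ which induces an equivalence of derived categories \cite{BK}. Its pushforward $\mathcal V$ to $\mathcal B$ is a vector bundle of rank two.

Replacing $\mathcal U$ by its twist by a line bundle from $\mathcal B$ changes neither $\mathcal A=\mathcal End(\mathcal V)$ nor $\mathcal U\otimes\mathcal V^\vee$. Scalar automorphisms of $\mathcal U$ act trivially on both. So both sheaves glue, and we get a $\mathcal T$-linear functor
$$D^b(D)\longrightarrow D^b(\mathcal B,\mathcal A).$$
It is an equivalence \'etale locally on $\mathcal T$. Its adjunction morphisms commute with \'etale base change, so it is an equivalence.

Translation by $\epsilon$ on a genus one curve acts on $\Pic^2$ as translation by $2\epsilon$. So $\mu_q$ acts freely on its fiber of $\mathcal B$, while $\mu_2$ acts trivially on its fiber. Hence the coarse space of $\mathcal B$ is the smooth surface $B$, and $\mathcal B$ is its square root stack along the fiber $\Delta$ over $0$.

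Let $E$ be the geometric fiber of $D\to\mathcal T$ over $0$, on which $\mu_2$ acts by a translation $\epsilon$ of order two. Then $\Delta=\Pic^2E$. For $L\in\Delta$, the translation acts nontrivially on the pencil $|L|=\PP(\mathcal V_L)$. Its two fixed points are divisors of the form $\{x,x+\epsilon\}$. As $L$ varies, they form the connected \'etale double cover $E/\epsilon\to\Delta$.

So, \'etale locally along $\Delta$, we have $\mathcal A\cong\mathcal End(\oh\oplus\oh\otimes\mathrm{sgn})$. Let $\Lambda$ be the pushforward of $\mathcal A$ to $B$. Both characters of $\mu_2$ occur, so pushforward identifies $\mathcal A$-modules with $\Lambda$-modules.

The algebra $\Lambda$ is Azumaya of rank four away from $\Delta$. Along $\Delta$ it is \'etale locally $\left(\begin{smallmatrix}\oh&\oh\\ t\oh&\oh\end{smallmatrix}\right)$, the even Clifford algebra of $xy+tz^2$. An algebra which is locally the even Clifford algebra of a ternary form is the even Clifford algebra of a conic bundle, which is locally given by those forms \cite{CI}. This conic bundle $X_b\to B$ has smooth total space and discriminant $\Delta$. Its discriminant double cover is $E/\epsilon\to\Delta$, which is connected, so $X_b$ is standard. By (F2),
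$$\Ku(X_b)\simeq D^b(B,\Lambda)\simeq D^b(\mathcal B,\mathcal A)\simeq D^b(D).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_counter}]
Let $b$ range over the $(q-1)/2$ numbers $1,3,\dots,q-2$. The conic bundles $X_b$ are of elliptic type. By Proposition~\ref{prop_dolgachev} and \eqref{eq_bridgeland}, their Kuznetsov components are all equivalent to $D^b(D_1)$.

Suppose that $X_b$ and $X_{b'}$ are birational. On $B_b$ we have
$$4K+\Delta\sim(q-4)F_0,\qquad 2K+\Delta\sim(q-2)F_0.$$
The first class is effective, so Lemma~\ref{lem_square} gives a birational map $\varphi\colon B_b\dashrightarrow B_{b'}$. Large multiples of the second class define the elliptic fibration, so $\varphi$ covers an automorphism $h$ of $\PP^1$. This automorphism preserves the $j$-function. It fixes $0$, because $\varphi$ matches the discriminants. Hence $h$ is the identity.

So the torsors $2b\xi$ and $2b'\xi$ are isomorphic as curves over $k$. As in Uehara's study of Fourier--Mukai partners of rational elliptic surfaces \cite{Ueh}, this forces $2b\xi=\pm2b'\xi$, since the only automorphisms of the elliptic curve $J_\eta$ are $\pm1$. The class $2\xi$ has order $q$, so $b\equiv\pm b'\pmod q$. Both numbers are odd and smaller than $q$, so $b=b'$.
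\end{proof}

\begin{rem}
For Calabi--Yau type, Proposition~\ref{prop_ring} gives only a ring of Laurent polynomials, and the kernel of an equivalence may have full support. The two conic bundle structures of a Verra threefold are of this type. Our method does not decide Question~\ref{ques_torelli} in this case; see \cite{GRZ,JM} for results on general members of some of these families.
\end{rem}

\end{document}
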